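\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Pj}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\diag}{\operatorname{diag}}

\title{Universal dynamics in the bifurcation locus of endomorphisms of $\Pj^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\ge2$ and let $d$ be large. We construct an open set of degree $d$ endomorphisms of $\Pj^k$ in which the Baire generic map is universal: every automorphism of $\C^k$, and in particular every H\'enon map of every degree when $k=2$, is a limit of its rescaled first return maps. This open set lies in the bifurcation locus and its complement has exponentially small volume. For all of its elements, the support of the equilibrium measure is the complement of the Fatou set. The proof combines Gaussian concentration, a blender in the space of flags, and a renormalization scheme which controls arbitrarily many critical passages with a fixed number of parameters.
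\end{abstract}

\maketitle

\noindent{\small\emph{Key words}: holomorphic dynamics, bifurcations, renormalization, blenders, random polynomials.}

\section{Introduction}

\subsection{Main definitions and results}

By the work of Ma\~n\'e--Sad--Sullivan \cite{MSS} and Lyubich \cite{Ly}, stable maps are dense in every holomorphic family of rational maps of $\Pj^1$. The finiteness of the critical set also limits what can happen at the remaining parameters. A map of degree $d$ has at most $2d-2$ attracting cycles, and McMullen \cite{McM} showed that small copies of the bifurcation loci of the families $z^n+c$ are dense in every bifurcation locus.

Berteloot, Bianchi and Dupont \cite{BBD} founded the corresponding theory on the space $\mathcal H_d(\Pj^k)$ of degree $d$ endomorphisms of $\Pj^k$. It has since been completed for arbitrary families \cite{BB,BJX}. As in \cite{BBD}, the \emph{Julia set} $J(f)$ is the support of the equilibrium measure of $f$, and $L(f)$ is the sum of the Lyapunov exponents of this measure. The \emph{bifurcation locus} is the support of $dd^cL$.

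The question whether this locus can have interior points was raised in \cite{BBD} and answered positively in \cite{BT,Du,Ta,Bi1,GTV}, by constructions near special maps. These works leave open how large the interior is (see \cite[\S1]{Du}) and which dynamics occur in it. We show that in large degree it fills almost the whole space, and that a generic map in it contains approximate copies of all invertible holomorphic dynamics on $\C^k$.

\begin{defn}\label{def:lim}
An entire map $\Phi:\C^k\to\C^k$ is a \emph{renormalization limit} of $f\in\mathcal H_d(\Pj^k)$ if there are integers $p_n\to\infty$ and invertible affine maps $\psi_n$ of the chart $\C^k\subset\Pj^k$, with linear parts tending to $0$, such that:
\begin{enumerate}
\item $\psi_n^{-1}\circ f^{p_n}\circ\psi_n\to\Phi$ locally uniformly;
\item for each compact set $K$ and $n$ large, $f^j(\psi_n(K))\cap\psi_n(K)=\emptyset$ for $0<j<p_n$.
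\end{enumerate}
The map $f$ is \emph{universal} if every holomorphic automorphism of $\C^k$ is a renormalization limit of $f$.
\end{defn}

Let $\mathcal S$ be the closure, for locally uniform convergence, of the semigroup generated by the affine self-maps of $\C^k$ and the fold
$$Q(z)=(z_1^2,z_2,\dots,z_k).$$
For $k\ge2$ it contains all automorphisms of $\C^k$. It also contains $(x,y)\mapsto(P(x),0)$ for every entire map $P:\C^m\to\C^m$ with $2m\le k$ (Proposition \ref{prop:S}).

The space $\mathcal H_d(\Pj^k)$ is Zariski open in a projective space. We denote by $\mathrm{vol}$ its Fubini--Study probability measure, for the usual unitarily invariant norm on polynomials (see \S\ref{ss:resc}).

\begin{thm}\label{main}
Let $k\ge2$. There are $c>0$ and $d_0$ such that, for every $d\ge d_0$, there is an open set $\mathcal W_d\subset\mathcal H_d(\Pj^k)$ with $\mathrm{vol}(\mathcal W_d)\ge1-e^{-cd}$ and the following properties.
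\begin{enumerate}
\item[(A)] For $f$ in a residual subset of $\mathcal W_d$, every element of $\mathcal S$ is a renormalization limit of $f$. In particular $f$ is universal.
\item[(B)] For every $f\in\mathcal W_d$, the Fatou set of $f$ is $\Pj^k\setminus J(f)$.
\item[(C)] The set $\mathcal W_d$ is contained in the bifurcation locus.
\end{enumerate}
\end{thm}

The main assertion is (A). The degree $d$ is fixed there, so the parameter space has finite dimension, while the limits range over an infinite-dimensional set. Assertion (B) shows that the chaotic part of the copies lies in $J(f)$, the set with which the theory of \cite{BBD} is concerned.

\begin{cor}\label{cor}
Let $f$ belong to the residual set of Theorem \ref{main}.
\begin{enumerate}
\item The $k$-tuples of multipliers of the cycles of $f$ are dense in $\C^k$. In particular $f$ has infinitely many attracting cycles.
\item Let $K$ be a compact hyperbolic set of an automorphism $\Phi$ of $\C^k$. Then some iterate of $f$ has a hyperbolic set $K'$ on which it is topologically conjugate to $\Phi|_K$. If the unstable dimension is positive on $K$, then $K'\subset J(f)$.
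\end{enumerate}
\end{cor}

Some restriction on the limits is unavoidable (Remark \ref{rem:prime}). Our proof needs $d$ to be large. Assertion (A) concerns Baire generic maps, and we make no claim about Lebesgue typical ones.

\subsection{Sketch of the proofs and related work}

Universal maps were found in smooth dynamics by Bonatti and D\'iaz \cite{BD2}, by Gonchenko, Turaev and Shilnikov \cite{GTS}, and by Turaev \cite{Tu}. The idea of approximating an arbitrary map by a long composition of H\'enon-like maps, each produced by one tangency, is Turaev's. Those works perturb in an infinite-dimensional space and use new parameters for each factor. In holomorphic dynamics, open sets where generic maps have infinitely many sinks were built by Buzzard \cite{Bu} and Biebler \cite{Bi2}. We know of no earlier finite-dimensional family in which generic maps are universal.

The proof has three parts. In Section \ref{sec:random} we show that, with probability at least $1-e^{-cd}$, \emph{every} holomorphic disc of definite size passes through points where $f$ is close to a prescribed model at scale $d^{-1/2}$. We use the scaling limit of \cite{BSZ} and a concentration argument in the style of Nazarov and Sodin \cite{NS}.

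In Section \ref{sec:blender} we take linear models and obtain a repeller, lifted to the space of flags, which meets every disc of a certain class. This is a blender in the sense of \cite{BD1}. Blenders were brought to bifurcation theory on $\Pj^k$ by Dujardin \cite{Du}, and were lifted to Grassmannians by Barrientos and Raibekas \cite{BR}. Since $k\ge2$, the critical set contains discs. In Section \ref{sec:crit} we deduce that, for every nearby map, some critical values lie on the repeller with a prescribed tangency.

In Section \ref{sec:ren} we join such critical points by long orbit segments in the repeller. In suitable anisotropic charts each segment acts as a map
$$z\mapsto(z_2,\dots,z_k,\alpha z_1^2+b\cdot z+a),$$
whose coefficients we can choose. This is related to the multi-renormalizations of Berger \cite{Be}. Only boundedly many segments can be controlled at one time, so we keep exact control of the most recent ones and release the others. The later corrections are too small to affect a released segment. We take this device from Berger and Biebler \cite{BeBi}, who used it to build wandering domains. The additional points here are that all the coefficients of every segment are prescribed, and that the chain is closed up on its initial chart.

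\medskip
\noindent\emph{Notation.} We write $\|\cdot\|$ for the maximum of the moduli of the entries of a vector or a matrix, $|\cdot|$ for the Euclidean norm, and $\Delta$ for the unit polydisc of $\C^k$. The letters $c,C$ denote positive constants independent of $d$.

\section{Local models of a random endomorphism}\label{sec:random}

\subsection{Rescaled lifts}\label{ss:resc}

Let $\mathcal P_d$ be the space of $(k+1)$-tuples $F$ of homogeneous polynomials of degree $d$ in $k+1$ variables. We give it the Hermitian norm $\|F\|_d$ for which the monomials $\sqrt{d!/\alpha!}\,Z^\alpha$, placed in any component, are orthonormal. The standard complex Gaussian measure on $\mathcal P_d$ projects to $\mathrm{vol}$.

For $0\le\nu\le k$ let $\iota_\nu(w)=(w_1,\dots,w_\nu,1,w_{\nu+1},\dots,w_k)$. These maps define the standard charts of $\Pj^k$, and their closed unit polydiscs cover $\Pj^k$. Unless otherwise stated we work in the chart $\iota_0$ and write $F(w)$ for $F(1,w)$. Put
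$$\kappa_x(w)=\frac{1+\langle w,x\rangle}{\sqrt{1+|x|^2}}.$$
The identity $(1+|w|^2)(1+|x|^2)-|1+\langle w,x\rangle|^2=|w-x|^2+|(w-x)\wedge x|^2$ gives
\begin{equation}\label{eq:K}
1-C|w-x|^2\le\frac{|\kappa_x(w)|^2}{1+|w|^2}\le1-c|w-x|^2\qquad(w,x\in3\Delta).
\end{equation}
For $x\in2\overline\Delta$ we define the rescaled lift
$$F^x(z)=\kappa_x(w)^{-d}F(w),\qquad w=x+z/\sqrt d.$$

\begin{defn}
Let $\Phi:\C^k\to\C^{k+1}$ be a polynomial map. We call $x$ a \emph{$(\Phi,R,\eps)$-point} of $F$ if $\sup_{\|z\|\le R}\|F^x(z)-\Phi(z)\|<\eps$.
\end{defn}

\subsection{Every disc meets every model}

Let $\mathcal D_\delta$ be the set of holomorphic maps $\gamma:\D\to2\Delta$ with $\|\gamma'(0)\|\ge\delta$.

\begin{prop}\label{prop:random}
Fix $\Phi$ and $R,\eps,\delta>0$. There is $c>0$ such that, for $d$ large, some open subset of $\mathcal P_d$ of probability at least $1-e^{-cd}$ consists of maps $F$ with the following property. For every $\gamma\in\mathcal D_\delta$ there are at least $cd$ values of $t$ such that $|t|<1/2$, $\|\gamma'(t)\|\ge\delta/2$, and $\gamma(t)$ is a $(\Phi,R,\eps)$-point of $F$. These points are at mutual distance at least $c/\sqrt d$.
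\end{prop}

\begin{proof}
\emph{First step: one point.} We claim that there is $p>0$ such that, for $d$ large, each $x\in2\overline\Delta$ is a $(\Phi,R+1,\eps/4)$-point with probability at least $p$.

The components of $F$ are independent Gaussian functions with covariance $(1+\langle w,w'\rangle)^d$. With $s=1+|x|^2$ we have
$$\frac{1+\langle w,w'\rangle}{\kappa_x(w)\overline{\kappa_x(w')}}=1+\frac{h_x(z,z')}d+O(d^{-3/2}),\qquad h_x(z,z')=\frac{\langle z,z'\rangle}s-\frac{\langle z,x\rangle\langle x,z'\rangle}{s^2}.$$
The form $h_x$ is positive definite, so $h_x(z,z')=\langle A_xz,A_xz'\rangle$ for an invertible matrix $A_x$. Suppose that $d\to\infty$ and $x\to x_0$. The covariance of $F^x$ converges uniformly on $(R+2)\Delta$ to $\exp h_{x_0}$. Hence $F^x$ converges in law, as a holomorphic map on this polydisc, to $\sum_\alpha\xi_\alpha(A_{x_0}z)^\alpha/\sqrt{\alpha!}$, where the $\xi_\alpha$ are independent standard Gaussian vectors. The limit law charges every neighbourhood of a polynomial map. The claim follows by compactness of $2\overline\Delta$.

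\emph{Second step: one disc.} Choose $r<1/2$ so that $\|\gamma'(t)-\gamma'(0)\|\le\delta/2$ for all $|t|\le r$ and $\gamma\in\mathcal D_\delta$. Let $t_1,\dots,t_M$ be the points of $d^{-1/2}(\mathbb Z+i\mathbb Z)$ in $r\D$, so that $M\asymp d$. Fix $\gamma$. The points $x_j=\gamma(t_j)$ are at mutual distance at least $\delta/(2\sqrt d)$, so the polydiscs $x_j+d^{-1/2}(R+2)\Delta$ have bounded overlap. For $G\in\mathcal P_d$, the submean inequality and \eqref{eq:K} give
$$\sum_j\sup_{\|z\|\le R+1}\|G^{x_j}\|^2\le Cd^k\int_{\C^k}\frac{|G(w)|^2\,d\mathrm{Leb}}{(1+|w|^2)^{d+k+1}}=Cd^k\frac{\pi^kd!}{(d+k)!}\|G\|_d^2\le C\|G\|_d^2.$$
Let $\chi$ be the continuous function which is $1$ on $[0,\eps/4]$, is $0$ on $[\eps/2,\infty)$, and is affine in between. Put
$$\Psi(F)=\sum_j\chi\Big(\sup_{\|z\|\le R+1}\|F^{x_j}-\Phi\|\Big).$$
By the Cauchy--Schwarz inequality, $\Psi$ is $C\sqrt M$-Lipschitz. By the first step its mean is at least $pM$. An $\ell$-Lipschitz function of a standard complex Gaussian vector falls below its mean by $t$ with probability at most $e^{-t^2/\ell^2}$ \cite{Le}. Thus, with probability at least $1-e^{-cd}$, at least $pM/2$ of the $x_j$ are $(\Phi,R+1,\eps/2)$-points.

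\emph{Third step: all discs.} Truncate Taylor series at order $O(\log d)$ and discretize their coefficients. This gives a subset of $\mathcal D_\delta$ with at most $\exp(C\log^2d)$ elements which is $d^{-2}$-dense for the uniform norm on $\frac12\D$. With probability at least $1-e^{-cd}$, the conclusion of the second step holds for all of them.

If $\|x-x'\|\le d^{-2}$, then $F^{x'}(z)=(1+O(1/d))F^x(z+\sqrt d(x'-x))$. So if $x$ is a $(\Phi,R+1,\eps/2)$-point, then $x'$ is a $(\Phi,R,3\eps/4)$-point. This proves the property for all $\gamma$, with $3\eps/4$ in place of $\eps$. For fixed $d$, the linear maps $F\mapsto F^x$ are bounded uniformly in $x$. The property with $\eps$ therefore holds in a neighbourhood of $F$.
\end{proof}

Permuting the variables preserves the Gaussian measure, so the proposition holds in each standard chart.

\section{A blender in the space of flags}\label{sec:blender}

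\subsection{The open set $\mathcal W_d$}

Let $\mathfrak n$ be the space of strictly lower triangular $k\times k$ matrices. To $X\in\mathfrak n$ we attach the flag whose $l$-th space is spanned by the first $l$ columns of $I+X$. This identifies $\mathfrak n$ with an open subset of the flag manifold, on which $\mathrm{GL}_k(\C)$ acts. Thus $A\cdot X=X'$ means that $A(I+X)=(I+X')T$ with $T$ upper triangular. Scalars act trivially. Let $\Omega$ be the unit polydisc of $\C^k\times\mathfrak n$.

Put $\sigma=1/(16k)$, $R=8k$ and $\Sigma=\diag(1,\sigma,\dots,\sigma^{k-1})$. For $Y\in\mathfrak n$ with $\|Y\|\le1/4$, let $A_Y=(I+Y)\Sigma$. Then $\|A_Yz\|\le k\|z\|$, and
\begin{equation}\label{eq:AY}
A_Y\cdot X=Y+(I+Y)\Sigma X\Sigma^{-1},\qquad\|A_Y\cdot X-Y\|\le\tfrac1{16}\|X\|.
\end{equation}
Since $A_Y^{-1}\cdot Y=0$, there is $0<\eta<1/2$ such that
\begin{equation}\label{eq:eta}
\|A-A_Y^{-1}\|\le\eta\ \text{ and }\ \|X-Y\|\le2\eta\quad\Longrightarrow\quad\|A\cdot X\|<1/4.
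\end{equation}
Let $\mathcal Y$ be a finite $\eta$-dense subset of $\{\|Y\|\le1/4\}$. Our \emph{models} are the maps
$$\Phi_Y(z)=(1,A_Y^{-1}z)\ \ (Y\in\mathcal Y),\qquad\iota_\nu\ \ (0\le\nu\le k),\qquad\Phi_*(z)=(1,z_2,\dots,z_k,z_1^2).$$

Fix $\delta\le\eta/10$ so small that the following holds. If $\gamma:\D\to\Pj^k$ has Fubini--Study derivative at most $2$ on $\D$ and equal to $1$ at $0$, then some disc $t\mapsto\gamma(rt)$ belongs to $\mathcal D_\delta$ in one of the standard charts.

We then fix $\eps>0$, small in terms of the preceding constants. The constants in $O(\eps)$ depend only on $k$. Finally we take $d$ large.

Let $\mathcal G_d\subset\mathcal P_d$ be the intersection of the open sets given by Proposition \ref{prop:random}, for all models and all standard charts. We define $\mathcal W_d$ as the set of $f\in\mathcal H_d(\Pj^k)$ which have a lift in $\mathcal G_d$. It is open, and $\mathrm{vol}(\mathcal W_d)\ge1-e^{-cd}$. From now on we fix $f\in\mathcal W_d$ and a lift $F\in\mathcal G_d$.

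\subsection{Inverse branches}

A \emph{cell} is a pair $(x,Y)$, where $Y\in\mathcal Y$ and $x\in\frac14\Delta$ is a $(\Phi_Y,R,\eps)$-point of $F$. A map $\widetilde F\in\mathcal P_d$ is \emph{close to $F$ on the cells} if, for each cell $(x,Y)$, the point $x$ is a $(\Phi_Y,R,2\eps)$-point of $\widetilde F$. The constructions of this subsection and Lemma \ref{lem:blender} apply to all such maps, with the cells of $F$. We write them for $f$.

On a cell, $f(x+z/\sqrt d)=A_Y^{-1}z+O(\eps)$ for $\|z\|\le R$. So $f$ is injective on $x+4kd^{-1/2}\Delta$, and has an inverse branch $g$ on $2\Delta$ with
\begin{equation}\label{eq:g}
g(\zeta)=x+d^{-1/2}\big(A_Y\zeta+O(\eps)\big).
\end{equation}
This estimate may be differentiated twice. By \eqref{eq:AY}, the map
$$\widehat g(\zeta,Z)=\big(g(\zeta),Dg(\zeta)\cdot Z\big)$$
sends $\Omega$ into $\frac12\Omega$.

A \emph{word} $\bu=(u_1,\dots,u_n)$ is a finite sequence of cells, and an \emph{itinerary} is an infinite one. We set $g_\bu=g_{u_1}\circ\dots\circ g_{u_n}$ and define $\widehat g_\bu$ in the same way.

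\begin{lem}\label{lem:branch}
Let $\bu$ be a word of length $n$, let $(\zeta,Z)\in\Omega$, and let $(y,X)=\widehat g_\bu(\zeta,Z)$.
\begin{enumerate}
\item The set $\widehat g_\bu(\Omega)$ has diameter at most $2^{2-n}$.
\item We have $Dg_\bu(\zeta)(I+Z)=(I+X)\Theta U$. Here $U$ is upper triangular and unipotent with $\|U\|\le C$, and $\Theta=\diag(\theta_1,\dots,\theta_k)$. Each $\theta_l$ is a product of $n$ factors of the form $d^{-1/2}\sigma^{l-1}(1+O(\eps))$. In particular $|\theta_{l+1}/\theta_l|\le2^{-n}$.
\item If $\zeta+h\in\Delta$, then $g_\bu(\zeta+h)-y=Dg_\bu(\zeta)\big(h+O(\|h\|^2)\big)$, uniformly in $\bu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A holomorphic map $\Omega\to\frac12\Omega$ contracts the Kobayashi distance of $\Omega$ by a factor $1/2$. This distance dominates $\|\cdot\|$, and $\frac12\Omega$ has diameter $\log3$ for it.

(2) The upper triangular factor of $A_Y(I+Z)$ is $\Sigma$. By \eqref{eq:g}, the $i$-th letter therefore contributes an upper triangular factor $d^{-1/2}(\Sigma+O(\eps))$. We write it as $\Theta_iU_i$, with $\Theta_i$ diagonal and $U_i=I+O(\eps)$ unipotent. Put $\Theta_{>i}=\Theta_{i+1}\cdots\Theta_n$ and $\Theta=\Theta_{>0}$. Then
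$$\Theta_1U_1\cdots\Theta_nU_n=\Theta\prod_{i=1}^n\Theta_{>i}^{-1}U_i\Theta_{>i}.$$
The $i$-th factor of the last product is $I+O(2^{i-n}\eps)$, so this product is bounded.

(3) Let $G_i=g_{u_i}\circ\dots\circ g_{u_n}$, with $G_{n+1}=\mathrm{id}$, and let $h_i=G_i(\zeta+h)-G_i(\zeta)$. We have $\|h_{i+1}\|\le(C/\sqrt d)^{n-i}\|h\|$ and $h_i=Dg_{u_i}h_{i+1}+O(d^{-1/2}\|h_{i+1}\|^2)$. The operator norm of $DG_i(\zeta)^{-1}$ is at most $(C\sqrt d)^{n-i+1}$. Hence
$$DG_i(\zeta)^{-1}h_i-DG_{i+1}(\zeta)^{-1}h_{i+1}=O\big((C^3/\sqrt d)^{n-i}\|h\|^2\big).$$
It remains to sum over $i$.
\end{proof}

Let $\bu$ be an itinerary, and let $\bu|n$ be the word formed by its first $n$ letters. By (1), the sets $\widehat g_{\bu|n}(\Omega)$ shrink to a point $(y_\bu,X_\bu)\in\frac12\Omega$.

\subsection{The covering property and the Julia set}

Let $\mathcal A$ be the set of holomorphic discs $\Gamma=(\gamma,\Xi):\D\to\frac14\Omega$ with $\|\gamma'(0)\|\ge1/10$.

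\begin{lem}\label{lem:blender}
Every disc in $\mathcal A$ passes through $(y_\bu,X_\bu)$ for some itinerary $\bu$.
\end{lem}

\begin{proof}
Let $\Gamma\in\mathcal A$. Choose $Y\in\mathcal Y$ with $\|\Xi(0)-Y\|\le\eta$, and replace $\Gamma(t)$ by $\Gamma(\eta t)$. Then $\gamma\in\mathcal D_\delta$, and $\|\Xi-Y\|\le2\eta$ on $\D$ by the Schwarz lemma. Proposition \ref{prop:random} gives $|t_0|<1/2$ such that $(\gamma(t_0),Y)$ is a cell $u$ and $\|\gamma'(t_0)\|\ge\delta/2$.

Put $v=A_Y^{-1}\gamma'(t_0)$ and $t(s)=t_0+s/(8\|v\|\sqrt d)$ for $s\in\D$. Then
\begin{equation}\label{eq:zoom}
f(\gamma(t(s)))=\frac{sv}{8\|v\|}+O(\eps)+O(d^{-1/2}).
\end{equation}
Along this disc, $d^{-1/2}Df=A_Y^{-1}+O(\eps)$. By \eqref{eq:eta} and \eqref{eq:zoom}, the disc
$$\Gamma_1(s)=\Big(f(\gamma(t(s))),\ Df(\gamma(t(s)))\cdot\Xi(t(s))\Big)$$
belongs to $\mathcal A$. Moreover $\widehat g_u\circ\Gamma_1(s)=\Gamma(t(s))$.

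Repeating this step, we obtain an itinerary $\bu$ such that each $\widehat g_{\bu|n}(\Omega)$ meets a fixed compact part of the original disc. That compact set contains $(y_\bu,X_\bu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (B)]
For each $\nu$ there is an $(\iota_\nu,R,\eps)$-point $x\in\frac14\Delta$. In the target chart $\iota_\nu$ we have $f(x+z/\sqrt d)=z+O(\eps)$. So $f(\Delta)$ contains the closed unit polydisc of each chart, that is, $f(\Delta)=\Pj^k$. As $J(f)$ is closed and totally invariant, it meets $\Delta$, and it contains all the points $y_\bu$.

Let $\gamma$ belong to $\mathcal D_\delta$ in some standard chart. It passes through an $(\iota_0,R,\eps)$-point $\gamma(t_0)$ as in Proposition \ref{prop:random}. The computation \eqref{eq:zoom}, with $v=\gamma'(t_0)$, shows that $s\mapsto(f(\gamma(t(s))),0)$ belongs to $\mathcal A$. By Lemma \ref{lem:blender}, the disc $\gamma$ meets $J(f)$.

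Now let $O$ be an open set which is not contained in the Fatou set. The derivatives of the iterates are unbounded on some compact subset of $O$. Brody's reparametrization lemma \cite{Br} gives $n$ and a disc $\varphi:\D\to O$ such that $f^n\circ\varphi$ has derivative $1$ at $0$ and at most $2$ on $\D$. By the choice of $\delta$, this disc meets $J(f)$. Hence $O$ meets $J(f)$. So the complement of the Fatou set is contained in $J(f)$, and the reverse inclusion holds for every endomorphism \cite{DS}.
\end{proof}

\section{Critical points and their jets}\label{sec:crit}

\subsection{A family of perturbations}

Put $N=\lceil\log d\rceil$. Apply Proposition \ref{prop:random} to the disc $t\mapsto(\frac34+\frac t8,0,\dots,0)$ and to the model $\Phi_*$. A ball of radius $d^{-1/4}$ contains $O(\sqrt d)$ of the resulting points. We can therefore select $k(N+1)$ of them at mutual distance at least $d^{-1/4}$. We call them the \emph{gates}. Their distance to $\frac12\Delta$ is at least $1/8$.

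A parameter $\la=(\la_x)$ consists of one affine map $\la_x:\C^k\to\C^k$ for each gate $x$. Its norm is the largest modulus of a coefficient. Let $f_\la$ be the map defined by
$$F_\la(w)=F(w)+\Big(0,\ \sum_x\kappa_x(x)\,\kappa_x(w)^{d-1}\la_x\big(\sqrt d\,(w-x)\big)\Big)\in\mathcal P_d.$$
Let $x$ be a gate or the centre of a cell, with the convention $\la_x=0$ in the second case. By \eqref{eq:K}, for $\|z\|\le R$,
\begin{equation}\label{eq:pert}
F_\la^x(z)-F^x(z)=\Big(0,\ \frac{\kappa_x(x)}{\kappa_x(x+z/\sqrt d)}\la_x(z)\Big)+O\big(e^{-c\sqrt d}\|\la\|\big).
\end{equation}

It follows that $F_\la$ is close to $F$ on the cells for all $\|\la\|<d$. On this large ball, the maps $\widehat g_{\bu,\la}$ and the points $(y_\bu(\la),X_\bu(\la))$ are holomorphic in $\la$ and bounded. The same is true of the logarithms of the factors $1+O(\eps)$ in Lemma \ref{lem:branch}(2). By Cauchy's estimates, all these functions are $C/d$-Lipschitz for $\|\la\|\le1$, uniformly in $\bu$.

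For $\la$ small, the gates are also $(\Phi_*,R,2\eps)$-points of $F_\la$. A point $\omega$ \emph{lies at the gate $x$} if $\|\omega-x\|\le\frac12d^{-1/2}$. We then write
$$j_\omega(\la)=\big(f_\la(\omega),\ d^{-1/2}Df_\la(\omega)\big).$$
This jet is an affine function of $\la$, because the first component of $F_\la$ does not vary.

\begin{lem}\label{lem:correct}
Let $E$ be a set of gates. For $x\in E$, let $\omega_x$ lie at $x$, and let $t_x$ be a jet-valued holomorphic function on $\{\|\la\|<d\}$ with $\|t_x\|\le\sqrt d$. Suppose that $\la^0$ and
$$e=\max_{x\in E}\|j_{\omega_x}(\la^0)-t_x(\la^0)\|$$
are small. Then there is $\la$ with $\|\la-\la^0\|\le Ce$ such that $j_{\omega_x}(\la)=t_x(\la)$ for all $x\in E$.
\end{lem}

\begin{proof}
We vary only the $\la_x$ with $x\in E$. By \eqref{eq:pert}, near a gate $x$ we have
$$f_\la(x+z/\sqrt d)=f(x+z/\sqrt d)+(1+O(\eps))\la_x(z)+O(e^{-c\sqrt d}\|\la\|).$$
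An affine map is determined by its $1$-jet at any one point. So the linear part $\ell$ of $(\la_x)_{x\in E}\mapsto(j_{\omega_x})_{x\in E}$ is invertible, and its inverse has norm at most $C$. The $t_x$ are $C/\sqrt d$-Lipschitz on the unit ball. Therefore $v\mapsto\ell^{-1}\big(t(\la^0+v)-j(\la^0)\big)$ is a $\frac12$-contraction of a ball $\{\|v\|\le Ce\}$ into itself. Its fixed point gives $\la$.
\end{proof}

\subsection{Marked critical points}

Let $S_0$ be the matrix with $S_0e_1=0$ and $S_0e_l=e_{l-1}$ for $l\ge2$.

\begin{defn}
A \emph{marked point} is a tuple $(\omega,Z,S,\bu)$ with the following properties. The point $\omega$ lies at a gate, $Z\in\mathfrak n$ is $O(\eps)$, the matrix $S=S_0+O(\eps)$ is strictly upper triangular, and $\bu$ is an itinerary with $X_\bu(0)=O(\eps)$. The marked point is \emph{anchored at $\la$} if
\begin{equation}\label{eq:anchor}
j_\omega(\la)=\Big(y_\bu(\la),\ (I+X_\bu(\la))\,S\,(I+Z)^{-1}\Big).
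\end{equation}
\end{defn}

The next lemma supplies such points without any change of parameter. It is false for $k=1$.

\begin{lem}\label{lem:marked}
For every small $\la$ and every gate $x$, there is a marked point at $x$ which is anchored at $\la$.
\end{lem}

\begin{proof}
Let $\varphi(z)=f_\la(x+z/\sqrt d)=(z_2,\dots,z_k,z_1^2)+O(\eps)$. We have $\det D\varphi=\pm2z_1+O(\eps)$. So the critical set of $\varphi$ contains a holomorphic disc
$$z(s)=(O(\eps),s/8,0,\dots,0),\qquad s\in\D.$$
The matrix $A=D\varphi(z(s))$ is singular and equals $S_0+O(\eps)$. Its kernel is spanned by $(I+Z(s))e_1$, where $Z(s)=O(\eps)$ is supported in the first column.

The matrix with columns $Ae_2,\dots,Ae_k,e_k$ is $I+O(\eps)$. Write it as $(I+X(s))T$, with $X(s)\in\mathfrak n$ and $T$ upper triangular. Then $X(s)=O(\eps)$ is holomorphic in $s$, and $S(s)=(I+X(s))^{-1}A(I+Z(s))$ is strictly upper triangular.

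Since $\varphi(z(s))=(s/8,0,\dots,0)+O(\eps)$, the disc $s\mapsto(\varphi(z(s)),X(s))$ belongs to $\mathcal A$. Lemma \ref{lem:blender}, applied to $f_\la$, gives $s$ and $\bu$ such that its value at $s$ is $(y_\bu(\la),X_\bu(\la))$. Take $\omega=x+z(s)/\sqrt d$, $Z=Z(s)$ and $S=S(s)$.
\end{proof}

To a marked point we attach the numbers $s_l=\sqrt d\,S_{l,l+1}$ for $1\le l<k$. We also let $q$ be the last coordinate of
$$\tfrac12(I+X_\bu(0))^{-1}D^2f(\omega)(v,v),\qquad v=(I+Z)e_1.$$
Then $s_l=\sqrt d\,(1+O(\eps))$ and $q=d\,(1+O(\eps))$.

\subsection{Misiurewicz parameters}

We recall from \cite[Theorem 1.6]{BBD} that $L$ is not pluriharmonic on a family which contains a \emph{Misiurewicz parameter}. It is enough that, at some parameter, a critical value coincides with a persistently repelling periodic point of the Julia set, and that the graph of this point is not contained in the set of critical values.

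\begin{proof}[Proof of Theorem \ref{main} (C)]
Consider the maps $f+b$ for small $b\in\C^k$. They belong to $\mathcal W_d$, so their Julia sets meet $\Delta$. Their inverse branches $\zeta\mapsto g(\zeta-b)$ are $\frac14$-Lipschitz in $\zeta-b$. Each itinerary $\bu$ thus defines a point $y_\bu[b]\in J(f+b)$, which is holomorphic and $\frac13$-Lipschitz in $b$.

By Lemma \ref{lem:marked} there is a critical point $\omega$ of $f$ with $f(\omega)=y_\bu[0]$ for some $\bu$. Let $\bu^n$ be the periodic itinerary which repeats $\bu|n$. Then $y_{\bu^n}[b]$ is a repelling periodic point, and $y_{\bu^n}[0]\to f(\omega)$. By the contraction principle, the equation $y_{\bu^n}[b]-b=f(\omega)$ has a solution $b_n\to0$.

The map $b\mapsto y_{\bu^n}[b]-b$ is open, so its image is not contained in the set of critical values of $f$. The critical values of $f+b$ are those of $f$ translated by $b$. Hence $b_n$ is a Misiurewicz parameter, and $L$ is not pluriharmonic near $f$.
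\end{proof}

\section{Renormalization}\label{sec:ren}

The aim of this section is the following density statement. Call an affine map of $\C^k$ \emph{generic} if the leading principal minors of its linear part are non-zero.

\begin{prop}\label{prop:chain}
Let $f\in\mathcal W_d$, and let $\Phi$ be a finite composition of generic affine maps and copies of $Q$. For $V\to\infty$ there are parameters $\la^*\to0$, integers $p\to\infty$ and invertible affine maps $\psi$, with linear parts tending to $0$, such that
$$\psi^{-1}\circ f_{\la^*}^p\circ\psi\to\Phi$$
locally uniformly. For each compact set $K$ and $V$ large, $f_{\la^*}^j(\psi(K))\cap\psi(K)=\emptyset$ for $0<j<p$.
\end{prop}

From now on $d$, $f$ and $\Phi$ are fixed, and all other objects depend on the real number $V$. Limits are taken as $V\to\infty$. Implied constants may depend on $d$, $f$ and $\Phi$, except in the symbol $O(1/\log d)$, where they depend only on $k$.

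\subsection{One passage near the critical set}

A \emph{scale} is a vector $\rho\in(\C^*)^k$, depending on $V$, such that
\begin{equation}\label{eq:scale}
\rho_1\to0,\qquad\rho_{l+1}/\rho_l\to0\ \ (l<k),\qquad\rho_1^2/\rho_k\to0.
\end{equation}
A marked point $(\omega,Z,S,\bu)$ and a scale $\rho$ define the chart
$$\psi(z)=\omega+(I+Z)\diag(\rho)z.$$

Consider a second marked point and scale, denoted with primes, an integer $n\to\infty$ and a parameter $\la^0\to0$. Put $(y(\la),X(\la))=\widehat g_{\bu|n,\la}(\omega',Z')$. Let $\theta_l(\la)$ be the corresponding numbers of Lemma \ref{lem:branch}(2), and set $\tau_l=\theta_l(\la^0)\rho'_l$. We assume that
\begin{equation}\label{eq:match}
\tau_l=s_l\rho_{l+1}\quad(1\le l<k)
\end{equation}
and that $q\rho_1^2/\tau_k\to\alpha\in\{0,1\}$.

Fix $a\in\C$ and $b\in\C^k$. Let $B$ be the matrix whose last row is $(b_1/\rho_1,\dots,b_k/\rho_k)$ and whose other rows vanish. The \emph{link equation} is
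\begin{equation}\label{eq:link}
j_\omega(\la)=\Big(y(\la)+a\tau_ke_k,\ (I+X(\la))\big(S+d^{-1/2}\tau_kB\big)(I+Z)^{-1}\Big).
\end{equation}

\begin{lem}\label{lem:link}
\begin{enumerate}
\item The right-hand sides of \eqref{eq:link} and \eqref{eq:anchor} differ by $O(2^{-n})$, uniformly for $\|\la\|<d$.
\item Suppose that $n\|\la-\la^0\|\to0$ and that \eqref{eq:link} holds up to an error $o(\tau_k)$. Then, locally uniformly,
$$\psi'^{-1}\circ f_\la^{n+1}\circ\psi\ \to\ h,\qquad h(z)=(z_2,\dots,z_k,\alpha z_1^2+b\cdot z+a).$$
For $K$ compact and $V$ large, $f_\la^j(\psi(K))\subset\frac12\Delta$ for $1\le j\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:branch}(1), $(y,X)-(y_\bu,X_\bu)=O(2^{-n})$. By Lemma \ref{lem:branch}(2) and \eqref{eq:match},
$$\frac{\tau_k}{\rho_k}=s_{k-1}\,\frac{\theta_k}{\theta_{k-1}}\,\frac{\rho'_k}{\rho'_{k-1}}=O(2^{-n}).$$
Since $\rho$ is a scale, both $\tau_k$ and $\tau_kB$ are $O(2^{-n})$.

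(2) Write $g=g_{\bu|n,\la}$ and $P=Dg(\omega')(I+Z')\diag(\rho')$. By Lemma \ref{lem:branch}(2), $P=(I+X)\Theta U\diag(\rho')$. As $U$ is bounded and unipotent upper triangular, $\diag(\rho')^{-1}U\diag(\rho')\to I$. Also $\log(\theta_l(\la)/\theta_l(\la^0))=O(n\|\la-\la^0\|)\to0$. Hence
$$P=(I+X)\diag(\tau)(I+o(1)).$$
By Lemma \ref{lem:branch}(3), locally uniformly in $\zeta$,
\begin{equation}\label{eq:G}
P^{-1}\big(g(\psi'(\zeta))-y\big)=\zeta+O(\rho_1'^2/\rho_k')\to\zeta.
\end{equation}

We now apply $\diag(\tau)^{-1}(I+X)^{-1}$ to the Taylor expansion of $f_\la(\psi(z))-y$ at $z=0$. Since $\tau_k/\tau_l\to0$ for $l<k$, the error in \eqref{eq:link} contributes $o(1)$. The other contributions are as follows.
\begin{itemize}
\item The constant term gives $ae_k$, because $(I+X)e_k=e_k$.
\item The linear term gives the matrix $\diag(\tau)^{-1}(\sqrt d\,S+\tau_kB)\diag(\rho)$. Its last row is $b$. For $l<k$, its $(l,l')$ entry is $0$ if $l'\le l$, is $1$ if $l'=l+1$, and is $O(\rho_{l'}/\rho_{l+1})=o(1)$ if $l'>l+1$.
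\item We have $\psi(z)-\omega=\rho_1(z_1v+o(1))$ with $v=(I+Z)e_1$. So the terms of order at least two give
$$\rho_1^2\diag(\tau)^{-1}\Big(\tfrac12z_1^2(I+X)^{-1}D^2f_\la(\omega)(v,v)+o(1)\Big).$$
Here $\rho_1^2/\tau_k$ is bounded, $\rho_1^2/\tau_l\to0$ for $l<k$, $\la\to0$ and $X-X_\bu(0)\to0$. This expression therefore tends to $\alpha z_1^2e_k$.
\end{itemize}
Thus $P^{-1}(f_\la(\psi(z))-y)\to h(z)$. By \eqref{eq:G}, there is $\zeta=h(z)+o(1)$ with $f_\la(\psi(z))=g(\psi'(\zeta))$. Then $f_\la^{n+1}(\psi(z))=\psi'(\zeta)$, and the intermediate iterates lie in images of inverse branches, hence in $\frac12\Delta$.
\end{proof}

\subsection{Closed chains: proof of Proposition \ref{prop:chain}}

Put $\beta=2^{2/(2k+1)}$, so that
$$\beta^k<2<\beta^{k+1}.$$
Write $\Phi=\Phi_{m-1}\circ\dots\circ\Phi_0$, where each $\Phi_i$ is either $Q$ or a generic affine map. By inserting identity maps we may assume that no two consecutive factors equal $Q$, that $\Phi_{m-1}$ is affine, and that $\beta^{km}\ge2\log d$.

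Each $\Phi_i$ is a composition $h_{ki+k-1}\circ\dots\circ h_{ki}$ of $k$ maps of the form found in Lemma \ref{lem:link}.
\begin{itemize}
\item For $Q$, take $(z_2,\dots,z_k,z_1^2)$ followed by $k-1$ cyclic shifts.
\item For a generic affine map $(A_1,\dots,A_k)$, the functions $(z_l,\dots,z_k,A_1,\dots,A_{l-1})$ are affine coordinates for each $l\le k$. So $A_l$ is an affine function of them, and this defines the $l$-th map.
\end{itemize}
Let $\alpha_j$ be the quadratic coefficient of $h_j$. It equals $1$ if $j=ki$ with $\Phi_i=Q$, and $0$ otherwise.

We shall construct marked points and scales $\rho^j$ indexed by $0\le j\le km$, where the index $km$ is identified with $0$. The $j$-th link joins the $j$-th point to the next one. Its length is $n_j$ and its coefficients are those of $h_j$. The indices $ki\le j<k(i+1)$ form \emph{block $i$}. Put $r_j=\beta^jV$ and
$$n_j=\Big\lceil\frac{r_j}{\log^2d}\Big\rceil\quad(j<km-1),\qquad n_{km-1}=\Big\lceil\frac{2r_{km}}{\log d}\Big\rceil.$$
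The last link is much longer than its neighbours. It serves to return to the initial scale.

\medskip
\noindent\emph{First step: the scales.} Put $\rho^0_l=\exp(-r_{l-1})$. Suppose that we are given $\rho^{ki}$, the marked points with indices $ki,\dots,k(i+1)$, and a small parameter $\la^i$. We use $\la^i$ as the parameter $\la^0$ of all the links of block $i$. The relations \eqref{eq:match} read
\begin{equation}\label{eq:diag}
\theta^j_l\rho^{j+1}_l=s^j_l\rho^j_{l+1}\qquad(1\le l<k).
\end{equation}
They relate entries $\rho^j_l$ having the same value of $j+l$. Each entry of an intermediate vector of the block is related in this way to exactly one entry of $\rho^{ki}$ or of $\rho^{k(i+1)}$. No entry of $\rho^{ki}$ is related to an entry of $\rho^{k(i+1)}$. So it suffices to choose $\rho^{k(i+1)}$, and this choice is free.

For $i=m-1$ we take $\rho^{km}=\rho^0$. For $i<m-1$ we take
$$\rho^{k(i+1)}_l=\exp(-r_{k(i+1)+l-1}),$$
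with one exception. If $\Phi_i=Q$, we define the first entry, which is related to $\rho^{ki+1}_k$, by the equation $\tau^{ki}_k=q^{ki}(\rho^{ki}_1)^2$.

To estimate these numbers, put
$$\bar r_t=\begin{cases}r_{km}&\text{if }t\ge km,\\2r_{t-k}&\text{if }t=k(i+1)\text{ and }\Phi_i=Q,\\r_t&\text{otherwise.}\end{cases}$$
We claim that, for $0\le j<km$,
\begin{equation}\label{eq:size}
-\log|\rho^j_l|=\bar r_{j+l-1}\big(1+O(1/\log d)\big),\qquad-\log|\tau^j_k|=\bar r_{j+k}\big(1+O(1/\log d)\big).
\end{equation}
Indeed, for $j<km-1$ the numbers $\log|\theta^j_l|$, $\log|s^j_l|$ and $\log|q^j|$ are $r_j\,O(1/\log d)$. For the last link, Lemma \ref{lem:branch}(2) and the bound $r_{l-1}\le2V\le r_{km}/\log d$ give
$$-\log|\theta^{km-1}_l\rho^0_l|=r_{km}\big(1+O(1/\log d)\big).$$
Each entry is obtained by at most $k$ of these relations from a prescribed entry or from an exceptional one. An exceptional entry comes from the square of a prescribed one, since no two consecutive factors equal $Q$. This proves \eqref{eq:size}.

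By the choice of $\beta$, we have $\bar r_t<r_{t+1}$ for all $t$, and $r_t\le\bar r_t$ for $t\le km$. For $0\le j<km$ we deduce:
\begin{enumerate}
\item[(i)] $\bar r_j<\bar r_{j+1}$;
\item[(ii)] $\bar r_{j+k-1}<r_{j+k}<2\bar r_j$;
\item[(iii)] $\bar r_{j+k}\le r_{j+k}<2\bar r_j$ if $\alpha_j=0$.
\end{enumerate}
The strict inequalities hold with ratios bounded away from $1$ in terms of $k$. For $d$ large they are not affected by the errors in \eqref{eq:size}.

By (ii), $(\rho^j_1)^2/\rho^j_k\to0$. By (i), $\rho^j_{l+1}/\rho^j_l\to0$ when $j+l-1<km$. When $j+l-1\ge km$, we have $l\ge2$, and \eqref{eq:diag} gives
$$\frac{\rho^j_{l+1}}{\rho^j_l}=\frac{\theta^j_l\,s^j_{l-1}}{\theta^j_{l-1}\,s^j_l}\cdot\frac{\rho^{j+1}_l}{\rho^{j+1}_{l-1}}.$$
The first factor is bounded. Iterating, we reach a ratio of consecutive entries of $\rho^{km}=\rho^0$, which tends to $0$. Thus every $\rho^j$ is a scale. Finally $q^j(\rho^j_1)^2/\tau^j_k\to\alpha_j$, by (iii) if $\alpha_j=0$ and by construction if $\alpha_j=1$. All the standing assumptions of Lemma \ref{lem:link} are satisfied.

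\medskip
\noindent\emph{Second step: the parameters.} Divide the gates into groups $G_0,\dots,G_N$ of $k$ gates each. Block $0$ uses $G_0$. Block $i\ge1$ uses the group $G_s$ with $1\le s\le N$ and $s\equiv i \pmod N$. The $k$ marked points of a block lie at the $k$ gates of its group. Any $N$ consecutive blocks use distinct gates.

We construct parameters $\la^0=0,\la^1,\dots,\la^m$, tending to $0$, with these two properties:
\begin{itemize}
\item if $i<m$, the marked points of block $i$ are anchored at $\la^i$;
\item the link equations of the blocks $i'\ge0$ with $i-N+1\le i'<i$ hold at $\la^i$.
\end{itemize}
For $i=0$ we use Lemma \ref{lem:marked}.

Suppose that $\la^i$ is known, with $i<m$. If $i<m-1$, Lemma \ref{lem:marked} provides marked points for block $i+1$ which are anchored at $\la^i$. The first step then defines the scales and the link equations of block $i$. Consider the system formed by:
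\begin{itemize}
\item the link equations of the blocks $i'\ge0$ with $i-N+2\le i'\le i$;
\item the equations \eqref{eq:anchor} for block $i+1$, if $i<m-1$.
\end{itemize}
These equations concern distinct gates. Their right-hand sides are holomorphic and bounded by $\sqrt d$ on $\{\|\la\|<d\}$. At $\la^i$ they all hold exactly, except those of block $i$, which hold up to $O(2^{-n_{ki}})$ by Lemma \ref{lem:link}(1). Lemma \ref{lem:correct} gives a solution $\la^{i+1}$ with
\begin{equation}\label{eq:step}
\|\la^{i+1}-\la^i\|=O(2^{-n_{ki}}).
\end{equation}
This completes the induction. Put $\la^*=\la^m$.

\medskip
\noindent\emph{Third step: the released links.} Let $j$ belong to block $i$. Since $n_j=O(V)$, the bound \eqref{eq:step} gives $n_j\|\la^*-\la^i\|\to0$.

If $i+N-1\ge m$, the $j$-th link equation holds exactly at $\la^*$. Otherwise it holds at $\la^{i+N-1}$. Both of its sides are Lipschitz in $\la$, uniformly in $V$. By \eqref{eq:step}, it holds at $\la^*$ up to an error $O(2^{-n_{k(i+N-1)}})$. As $N\ge\log d$ and $d$ is large in terms of $k$,
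$$n_{k(i+N-1)}\ge\frac{\beta^{k(N-1)}}{\log^2d}\,r_{ki}\ge20\,r_{ki}.$$
On the other hand $\bar r_{j+k}<r_{ki+2k}<4r_{ki}$, so $|\tau^j_k|\ge\exp(-5r_{ki})$ by \eqref{eq:size}. The error is therefore $o(\tau^j_k)$. Note that the lower bound required on $d$ does not depend on $m$.

Lemma \ref{lem:link}(2) now applies to every link, at the single parameter $\la^*$. Let $\psi_j$ be the $j$-th chart. Then
$$\psi_{j+1}^{-1}\circ f_{\la^*}^{n_j+1}\circ\psi_j\to h_j.$$
Since $\psi_{km}=\psi_0$, composing these maps gives the required convergence, with $\psi=\psi_0$ and $p=\sum_j(n_j+1)$.

For $K$ compact, the iterates of $\psi_0(K)$ before time $p$ lie in $\frac12\Delta$ or very near the marked points with indices $0<j<km$. None of these points lies at the gate of index $0$, because $G_0$ is used only once. So these iterates avoid $\psi_0(K)$. \qed

\subsection{Proofs of Theorem \ref{main} (A) and Corollary \ref{cor}}

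The compositions considered in Proposition \ref{prop:chain} are dense in $\mathcal S$. Choose a countable dense family of them. For $\Phi$ in this family and an integer $r\ge1$, let $\mathcal U(\Phi,r)$ be the set of $f\in\mathcal W_d$ for which there are $p\ge r$ and an invertible affine map $\psi$ such that:
\begin{itemize}
\item the linear part of $\psi$ has norm less than $1/r$;
\item $\|\psi^{-1}\circ f^p\circ\psi-\Phi\|<1/r$ on $r\overline\Delta$;
\item $f^j(\psi(r\overline\Delta))\cap\psi(r\overline\Delta)=\emptyset$ for $0<j<p$.
\end{itemize}
This set is open, and it is dense in $\mathcal W_d$ by Proposition \ref{prop:chain}. If $f$ belongs to all the $\mathcal U(\Phi,r)$, a diagonal argument shows that every element of $\mathcal S$ is a renormalization limit of $f$. With Proposition \ref{prop:S}, this proves (A).

For the first assertion of the corollary, let $\Phi$ be a linear automorphism without the eigenvalue $1$. For $n$ large, $\psi_n^{-1}\circ f^{p_n}\circ\psi_n$ has a fixed point near $0$, whose multipliers are close to the eigenvalues of $\Phi$. By Definition \ref{def:lim}(2), it gives a cycle of $f$ of exact period $p_n$.

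For the second assertion, the rescaled iterates converge to $\Phi$ in the $C^1$ topology near $K$. The structural stability of hyperbolic sets \cite[Theorem 18.2.1]{KH} provides $K'$. If the unstable dimension is positive, the derivatives of the iterates of $f$ are unbounded at every point of $K'$. So $K'$ avoids the Fatou set, and $K'\subset J(f)$ by (B). \qed

\begin{rem}\label{rem:prime}
{\rm No map in $\mathcal H_d(\Pj^k)$ has all entire maps as renormalization limits. Let $\ell>d^k$ be prime and let $\Phi(z)=(z_1^\ell,z_2,\dots,z_k)$. If $\psi^{-1}\circ f^p\circ\psi$ were close to $\Phi$ on $2\Delta$, then a component of $f^{-p}(\psi(\Delta))$ would be mapped onto $\psi(\Delta)$ with degree $\ell$. But this degree is a product of degrees of proper restrictions of $f$, and each of them is at most $d^k$.}
\end{rem}

\appendix

\section{The semigroup generated by the fold and the affine maps}

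We use the theorem of Anders\'en and Lempert \cite{AL}. Write $z=(z',z_k)$. For $k\ge2$, the linear automorphisms and the maps
$$(z',z_k)\mapsto\big(z',e^{g(z')}z_k+h(z')\big),\qquad g,h\text{ entire},$$
generate a dense subgroup of the automorphism group of $\C^k$.

\begin{prop}\label{prop:S}
Let $k\ge2$. The semigroup $\mathcal S$ contains every automorphism of $\C^k$. If $2m\le k$ and $P:\C^m\to\C^m$ is entire, it contains the map $(x,y)\mapsto(P(x),0)$ of $\C^m\times\C^{k-m}$.
\end{prop}

\begin{proof}
Let $\mathfrak g$ be the set of entire vector fields $W$ with the following property. For every $a\in\C$, every ball $B$, every $\eta>0$ and all small $t>0$, some $\varphi\in\mathcal S$ satisfies
$$\|\varphi-\mathrm{id}-taW\|\le\eta t\quad\text{on }B.$$
By composing such maps, we see that $\mathfrak g$ is a complex vector space. It is closed under locally uniform limits. It is also invariant under conjugation by any automorphism which belongs to $\mathcal S$ together with its inverse. If $W\in\mathfrak g$ is complete, the convergence of Euler's scheme shows that its time-one map belongs to $\mathcal S$.

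For $a\ne0$, the map $(z_1+taz_1^2,z_2,\dots,z_k)$ is obtained by composing $Q$ with affine maps. So $z_1^2\partial_1\in\mathfrak g$. By linear conjugation, $\ell(z)^2v\in\mathfrak g$ for every linear form $\ell$ and every constant vector $v$ with $\ell(v)\ne0$. Passing to the limit removes this last condition. In particular $z_k^2\partial_k$ and $z_1^2\partial_k$ belong to $\mathfrak g$.

Suppose that $z_1^n\partial_k\in\mathfrak g$. Then the shears $z_k\mapsto z_k+az_1^n$ belong to $\mathcal S$. Conjugating $z_k^2\partial_k$ by them gives $(z_k+az_1^n)^2\partial_k\in\mathfrak g$ for every $a\in\C$. Hence $z_1^nz_k\partial_k$ and $z_1^{2n}\partial_k$ belong to $\mathfrak g$. By induction this holds whenever $n\ge2$ is a power of $2$.

The functions $(\ell(z')+a)^n$, for linear forms $\ell$ and $a\in\C$, span the polynomials of degree at most $n$ in $z'$. By affine conjugation and passage to the limit, $h(z')\partial_k$ and $h(z')z_k\partial_k$ belong to $\mathfrak g$ for every entire $h$. These fields are complete. Their time-one maps and the linear maps generate the dense subgroup of the Anders\'en--Lempert theorem. So $\mathcal S$ contains all automorphisms.

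For the last assertion, write $z=(x,y,u)$ with $x,y\in\C^m$. Compose the linear map $z\mapsto(x,0,0)$, the automorphism $z\mapsto(x,y+P(x),u)$, and the linear map $z\mapsto(y,0,0)$, in this order.
\end{proof}

\end{document}
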